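\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ent}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Global Hydrodynamic Limit by Kraichnan Shear Noise for Lattice Gases with Several Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

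\begin{abstract}
We study finite-range lattice gases with product equilibria and any number of conservation laws, in dimension $d\ge 2$ and under Euler scaling. Their hydrodynamic limit is in general known only while the macroscopic solution is smooth. We stir the gas by random unit slips of lattice slabs, which break a given bond at a bounded microscopic rate. If this rate exceeds an explicit multiple of the Lipschitz constant of the flux, the limit exists for all times and all measurable initial profiles. It is the pathwise unique weak solution of the Euler system of the gas with a transport noise of Kraichnan type, whose variance can be arbitrarily small. The main step is a two-block estimate in Euler scaling, which we obtain from a lattice version of the anomalous regularization found by Coghi and Maurelli \cite{CM}.
\end{abstract}

\section{Introduction}

We derive from a microscopic dynamics, on an arbitrary time interval $[0,T]$, the stochastic system of conservation laws
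\begin{equation}\label{SPDE}
\partial_t U+\Div F(U)+\dot W\circ\nabla U=0\qquad\text{on }\T^d=\R^d/\Z^d,\quad d\ge 2.
\end{equation}
Here $U$ takes values in $\R^m$, $F$ is the $\R^{m\times d}$-valued flux of a lattice gas, and the noise is understood in the Stratonovich sense. The field $W$ is a sum of independent shears, hence divergence free:
\begin{equation*}
W(t,x)=\sum_{i\ne j}\ \sum_{q\in\Z}W^{ij}_q(t)\,e^{2\pi\ii qx_j}\,e_i .
\end{equation*}
The $W^{ij}_q$ are jointly Gaussian complex Brownian motions with $W^{ij}_{-q}=\overline{W^{ij}_q}$. They are orthogonal for distinct triples $(i,j,q)$, and
\begin{equation}\label{gamma}
\E|W^{ij}_q(1)|^2=\gamma(q):=\int_0^1g(w)\,\frac{\sin^2(\pi qw)}{\pi^2q^2}\,\dd w ,
\end{equation}
where $g:[0,1]\to[0,\infty)$ is a Lipschitz function and the fraction is $w^2$ for $q=0$. We set
\begin{equation}\label{Lambda}
\Lambda=\int_0^1g(w)\,\dd w,\qquad \kappa=\frac{d-1}{2}\sum_q\gamma(q)=\frac{d-1}2\int_0^1w\,g(w)\,\dd w .
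\end{equation}
Since $\gamma(q)\sim\Lambda/(2\pi^2q^2)$, this is a Kraichnan noise \cite{Kra} of spatial regularity $1/2$. The number $\Lambda$ measures its roughness, while $\E|W(1,x)|^2=2d\kappa$ measures its size.

\subsection{Motivations}

Consider a particle system on a torus of side $N$ with $m$ conserved quantities, observed at times of order $N$. Their densities are expected to solve
\begin{equation}\label{Euler}
\partial_tu+\Div F(u)=0 .
\end{equation}
The relative entropy method of Yau \cite{Yau} proves this for many models with some randomness in the dynamics, for as long as \eqref{Euler} has a smooth solution. See Olla, Varadhan and Yau \cite{OVY} for Hamiltonian systems with weak noise, and T\'oth and Valk\'o \cite{TV} for lattice gases with several conservation laws. Smooth solutions usually break down in finite time, and it is a long-standing problem to describe the particle system afterwards.

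For attractive systems with one conservation law, Rezakhanlou \cite{Rez} proved convergence to the entropy solution for all times and in every dimension. Much less is known for $m\ge2$, apart from models with an order structure or an integrable one, such as hard rods \cite{BDS}. The work closest to ours is that of Fritz and T\'oth \cite{FT}. They treated a two-component lattice gas on the circle, with its symmetric part accelerated by a factor much larger than $\sqrt N$. By compensated compactness they showed that all limit points are entropy solutions of the Leroux system. The method was applied to anharmonic chains in \cite{Fri,MO}. As pointed out in \cite{FT}, it is confined to one space dimension and leaves open the uniqueness of the limit.

For $d\ge2$ and $m\geq 2$ there are two obstacles. The first is microscopic. To express the current through the macroscopic densities, one needs the two-block estimate of Guo, Papanicolaou and Varadhan \cite{GPV}, which excludes oscillations on scales between $1$ and $N$. Its usual proof requires diffusive scaling. In Euler scaling the same argument leads only to measure-valued solutions, see \cite[Chapter 8]{KL}. The second obstacle is macroscopic. Multidimensional systems have no well-posedness theory for large data, and entropy conditions do not ensure uniqueness \cite{DLS,CDK}.

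Rough transport noise is known to help with difficulties of the second kind. Coghi and Maurelli \cite{CM} discovered that Kraichnan noise produces a coercive term in the evolution of a negative Sobolev norm, and used it to prove pathwise uniqueness for the 2D Euler equations with unbounded vorticity. This anomalous regularization was developed for passive scalars in \cite{GGM}, for active scalars in \cite{BGM,GLP}, and on the torus in \cite{Row,LT}. The results of Rowan \cite{Row} include noises made of shears. These works all concern continuum equations.

We show that the same mechanism operates on the lattice and removes the first obstacle as well as the second. We add to the gas a random stirring that moves whole slabs rigidly by one lattice spacing. Similar moves are used to simulate sheared spin systems \cite{CGS}. To our knowledge, the result is the first Euler-scale limit that holds for all times and all data in a general class of multidimensional systems with several conservation laws. The stirring remains visible in the limit, as the small noise in \eqref{SPDE}. We do not solve the problem for the unstirred gas.

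\subsection{Main results}

\textbf{The gas.} Let $S$ be a finite set and $B=\{-r,\dots,r\}^d$, and fix rates $c:S^B\times S^B\to[0,\infty)$. A \emph{transition} is a pair $(\sigma,\sigma')$ with $c(\sigma,\sigma')>0$. Put $\Z_N=\Z/N\Z$. For a configuration $\eta\in S^{\Z_N^d}$, let $\tau_x\eta=\eta(x+\cdot)$, and let $\eta^{x,\sigma}$ be obtained by writing $\sigma$ on $x+B$. The generator of the gas is
\begin{equation*}
L_Nh(\eta)=\sum_{x\in\Z_N^d}\sum_{\sigma\in S^B}c\big(\tau_x\eta|_B,\sigma\big)\big(h(\eta^{x,\sigma})-h(\eta)\big).
\end{equation*}
We make three assumptions.
\begin{itemize}
\item[(H1)] \emph{Conservation laws.} There is a map $\xi:S\to\R^m$ such that every transition preserves $\sum_{y\in B}\xi(\sigma(y))$. The convex hull $\D$ of $\xi(S)$ has nonempty interior.
\item[(H2)] \emph{Product equilibrium.} There is a strictly positive probability $\nu$ on $S$ such that $\nu_N=\nu^{\otimes\Z_N^d}$ is invariant for $L_N$ for all large $N$.
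\end{itemize}
Call a probability $p$ on $S$ \emph{balanced} if every transition preserves $\prod_{y\in B}(p/\nu)(\sigma(y))$.
\begin{itemize}
\item[(H3)] \emph{Local ergodicity.} (a) In any configuration, the states of two neighboring sites can be exchanged by a chain of transitions and reversed transitions taking place within a fixed distance of them. (b) Two balanced probabilities that give the same mean to $\xi$ are equal.
\end{itemize}
These assumptions hold for multi-species exclusion processes, and for the lattice gas of Esposito, Marra and Yau \cite{EMY} that conserves mass and momentum. We check this in Appendix A, where the following lemma is also proved.

\begin{lem}\label{lem-Lip}
For each $u\in\D$ there is exactly one balanced probability $p_u$ under which $\xi$ has mean $u$. The map $u\mapsto p_u$ is Lipschitz on $\D$.
\end{lem}

For a local function $f$, that is, one depending on finitely many sites, put $\tilde f(u)=\int f\,\dd p_u^{\otimes\Z^d}$. This is a Lipschitz function on $\D$. The microscopic current $J$ and the flux $F$ are
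\begin{equation}\label{current}
J=\sum_{y\in B}R_y\otimes y,\qquad R_y(\eta)=\sum_\sigma c(\eta|_B,\sigma)\big(\xi(\sigma(y))-\xi(\eta(y))\big),\qquad F=\tilde J .
\end{equation}
We write $\Lip(F)$ for the Lipschitz constant of $F$ in the Euclidean norms of $\R^m$ and $\R^{m\times d}$.

\medskip
\noindent\textbf{The stirring.} Let $i\ne j$, $a\in\Z_N$, $1\le w\le N$ and $\varsigma=\pm1$, and put $I=\{a,\dots,a+w-1\}$. The corresponding \emph{slip} moves the state of every site $x$ with $x_j\in I$ to the site $x+\varsigma e_i$. Each slip occurs at rate $\frac12g(w/N)$, and $A_N$ denotes the resulting generator. We study the process $\eta_t$ with generator
\begin{equation*}
NL_N+A_N ,
\end{equation*}
built from independent Poisson clocks that are also independent of $\eta_0$. Its density field, and the Fourier coefficients of the displacement of the layers, are
\begin{equation*}
U^N_t(x)=\xi\big(\eta_t(\lfloor Nx\rfloor)\big),\qquad
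W^{N,ij}_q(t)=\frac1N\sum\varsigma\,\widehat{\one}_I(q),\qquad
\widehat{\one}_I(q)=\frac1N\sum_{y\in I}e^{-2\pi\ii qy/N}.
\end{equation*}
The middle sum runs over the slips of type $(i,j)$ that have occurred by time $t$. We identify $W^N$ and $W$ with their families of coefficients and use the product topology.

\medskip
\noindent\textbf{The limit equation.} Let $\K$ be the set of measurable maps $\T^d\to\D$, with the weak topology of $L^2$. It is compact, and metrized by the $H^{-1/2}$ norm. The It\^o form of \eqref{SPDE} is
\begin{equation*}
\dd U+\Div F(U)\,\dd t+\Div(U\otimes\dd W)=\kappa\Delta U\,\dd t .
\end{equation*}
Consider a filtration to which $W$ is adapted, and such that the increments of $W$ are independent of the past. A \emph{solution} is an adapted process with paths in $C([0,T];\K)$ such that, for every $k\in\Z^d$,
\begin{equation}\label{weak}
\dd\widehat U(k)=-2\pi\ii\,\widehat{F(U)}(k)\,k\,\dd t-4\pi^2\kappa|k|^2\widehat U(k)\,\dd t-2\pi\ii\sum_{i\ne j}k_i\sum_{q\in\Z}\widehat U(k-qe_j)\,\dd W^{ij}_q .
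\end{equation}
No entropy condition is imposed.

\begin{thm}\label{main}
Let $d\ge2$ and $T>0$. Assume {\rm(H1)--(H3)} and
\begin{equation}\label{threshold}
\Lambda>3\pi\Lip(F).
\end{equation}
For every $U_0\in\K$, equation \eqref{SPDE} has a pathwise unique solution $U$ starting from $U_0$, and it is adapted to the completed filtration of $W$. If $U_0^N\to U_0$ in probability in $\K$, then the following hold as $N\to\infty$.
\begin{itemize}
\item[\rm(i)] $(U^N,W^N)$ converges in law to $(U,W)$ in the Skorokhod topology on $[0,T]$.
\item[\rm(ii)] Jointly with {\rm(i)}, for every local function $f$ and every $\varphi\in C([0,T]\times\T^d)$,
\begin{equation}\label{local-eq}
\int_0^{\cdot}\frac1{N^d}\sum_x\varphi\Big(t,\frac xN\Big)f(\tau_x\eta_t)\,\dd t\ \longrightarrow\ \int_0^{\cdot}\!\int_{\T^d}\varphi\,\tilde f(U_t)\,\dd x\,\dd t\quad\text{in law in }C([0,T]).
\end{equation}
\item[\rm(iii)] Let $\bar U^N$ be the density field of a second copy of the gas, with the same slips and independent clocks for the transitions. Assume that the pair of initial configurations is independent of all clocks and that $\bar U_0^N\to U_0$ in probability. Then $\sup_{t\le T}\|U^N_t-\bar U^N_t\|_{H^{-1/2}}\to0$ in probability.
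\end{itemize}
\end{thm}

By (iii), the initial profile and the stirring determine the macroscopic evolution. The next result shows that this evolution obeys the second law, and that it stays close to the classical one for as long as the latter exists. Let $\Ent(u)=\sum_{s\in S}p_u(s)\log(p_u(s)/\nu(s))$.

\begin{prop}\label{prop-entropy}
The solution in Theorem \ref{main} satisfies $\E\int\Ent(U_t)\,\dd x\le\int\Ent(U_0)\,\dd x$ for all $t$. If \eqref{Euler} has a $C^2$ solution $u$ on $[0,T']\times\T^d$, with $u_0=U_0$ and with values in the interior of $\D$, then
\begin{equation*}
\sup_{t\le T'}\E\|U_t-u_t\|_{L^2}^2\le C\kappa ,
\end{equation*}
where $C$ does not depend on $g$.
\end{prop}

\begin{rmk}
\begin{itemize}
\item[\rm(1)] Condition \eqref{threshold} allows an arbitrarily small noise. If $g$ is supported in $[0,\varepsilon]$, then $\kappa\le(d-1)\Lambda\varepsilon/2$. The condition involves neither $T$ nor the data.
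\item[\rm(2)] In microscopic time, slips separate two given neighbors at a rate tending to $2(d-1)\Lambda$. This rate stays bounded, unlike the artificial viscosity in \cite{FT}. There are $O(N^2)$ slips in $[0,T]$, against $O(N^{d+1})$ transitions.
\item[\rm(3)] The initial laws need not be close to local equilibrium. Deterministic configurations are allowed.
\end{itemize}
\end{rmk}

\begin{rmk}
There are no shears in dimension one, so the construction needs $d\ge2$. We do not know whether the theorem holds for small $\Lambda>0$.
\end{rmk}

\subsection{Main strategy}

We follow the mean square of the Fourier modes of the conserved fields. Its mass lies in three ranges: macroscopic frequencies $|k|=O(1)$, microscopic frequencies $|k|\asymp N$, and the mesoscopic range in between. The two-block estimate says that the mesoscopic mass, which we call $V^\xi$, vanishes.

The slips act on this spectrum exactly as a symmetric Markov generator $\G_N$ on the set of frequencies. This is a lattice analogue of the closed spectral equation for transport noise used in \cite{LTZ,GGM,Row}. We prove that $\G_N$, applied to the weight $|k|^{-1}$, is asymptotically at most $-4\Lambda/3$ for $1\ll|k|\ll N$. Thus the slips produce a coercive $L^2$ term in the evolution of the $H^{-1/2}$ norm. The gas costs one derivative, so its contribution is the product of the $L^2$ norms of the density and of the current.

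Unlike in the continuum, the microscopic range carries thermal fluctuations of order one in $L^2$, and no coercivity can hold there. We therefore flatten the weight at low frequencies and steepen it slightly at high frequencies. Both changes are made by taking a minimum, which preserves upper bounds for a Markov generator. The outcome is
\begin{equation*}
\tfrac43\Lambda\, V^\xi\le4\pi\sqrt{V^\xi V^J},
\end{equation*}
where $V^J$ is the mesoscopic mass of the current. The one-block estimate, which is available in Euler scaling, gives $V^J\le\Lip(F)^2V^\xi$. Under \eqref{threshold} it follows that $V^\xi=0$.

The same coercivity with $N=\infty$ yields pathwise uniqueness. There we follow the scheme of \cite{CM}, measuring all components of the system in a single negative Sobolev norm as in \cite{JL}.

\subsection{Structure of paper and notations}

Section \ref{sec-spectrum} treats the action of the dynamics on Fourier modes and proves the coercivity estimate. The one-block and two-block estimates are in Section \ref{sec-blocks}, and Theorem \ref{main} is proved in Section \ref{sec-proof}. Appendix A contains Lemma \ref{lem-Lip} and the examples, and Appendix B the proof of Proposition \ref{prop-entropy}.

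The symbol $\lesssim$ hides constants that depend on the gas, on $g$ and on $T$, but not on $N$. The imaginary unit is $\ii$. Elements of $\Z_N$ are represented in $(-N/2,N/2]$, and $\Z_\infty=\Z$. For $t\in\R$ and $k\in\Z_N^d$ we put
\begin{equation*}
[t]=\frac N\pi\Big|\sin\frac{\pi t}N\Big|,\qquad[k]^2=\sum_{i=1}^d[k_i]^2,
\end{equation*}
with $[t]=|t|$ if $N=\infty$. Then $\frac2\pi|k|\le[k]\le|k|$ and $|k|-[k]\lesssim|k|^2/N$. For a local function $f$, possibly vector valued, its Fourier modes and block averages are
\begin{equation*}
\hat f(k)=\frac1{N^d}\sum_xf(\tau_x\eta)\,e^{-2\pi\ii k\cdot x/N},\qquad
f^\ell(x)=\frac1{(2\ell+1)^d}\sum_{|y|_\infty\le\ell}f(\tau_{x+y}\eta).
\end{equation*}
We regard $\xi$ as the local function $\xi(\eta(0))$. Parseval's identity gives $\sum_k|\hat f(k)|^2\le\|f\|_\infty^2$. Finally, for a function $v$ of the site and the configuration,
\begin{equation*}
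\|v\|_N^2=\E\int_0^T\frac1{N^d}\sum_x|v(x,\eta_t)|^2\,\dd t .
\end{equation*}

\section{The spectrum of the conserved fields}\label{sec-spectrum}

We first compute how the slips and the transitions act on $\hat\xi(k)$. We then prove the key estimate, Proposition \ref{key}, uniformly in $N\le\infty$.

\subsection{Action of the generator on Fourier modes}

Let $\gamma_N(q)=N^{-1}\sum_{w=1}^Ng(w/N)\,|\widehat\one_{\{0,\dots,w-1\}}(q)|^2$ and $\gamma_\infty=\gamma$. These functions are even, and $\gamma_N(q)\to\gamma(q)$ for each $q$. Since $\sum_q|\widehat\one_I(q)|^2=w/N$, we have
\begin{equation*}
\kappa_N:=\frac{d-1}2\sum_{q\in\Z_N}\gamma_N(q)=\kappa+O(N^{-1}).
\end{equation*}
Translating $I$ by $a$ multiplies $\widehat\one_I(q)$ by $e^{-2\pi\ii qa/N}$. Hence, for $q,q'\in\Z_N$,
\begin{equation}\label{orth}
\begin{split}
\sum_{a,w}g(w/N)\,\widehat\one_I(q)\overline{\widehat\one_I(q')}&=N^2\gamma_N(q)\,\one_{q=q'},\\
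\sum_{a,w}g(w/N)\,\widehat\one_I(q)&=N^2\,\one_{q=0}\sum_{q''\in\Z_N}\gamma_N(q'').
\end{split}
\end{equation}
For $q\ne0$ we have $|\widehat\one_I(q)|=|\sin(\pi qw/N)|/(\pi[q])$, and so
\begin{equation}\label{gamma-asym}
2\pi^2[q]^2\gamma_N(q)=\frac1N\sum_{w=1}^Ng\Big(\frac wN\Big)\Big(1-\cos\frac{2\pi qw}N\Big)=\Lambda+O\big([q]^{-1}\big).
\end{equation}
The last step is a summation by parts: $g$ is Lipschitz, and the partial sums of the cosines are bounded by $N/(\pi[q])$. An integration by parts gives the same estimate for $N=\infty$. In particular $\gamma_N(q)\lesssim q^{-2}$.

For $N\le\infty$ and bounded $\phi$ on $\Z_N^d$, define
\begin{equation}\label{G}
\G_N\phi(k)=4\pi^2\sum_{j=1}^d\big([k]^2-[k_j]^2\big)\sum_{q\in\Z_N}\gamma_N(q)\big(\phi(k+qe_j)-\phi(k)\big).
\end{equation}
The factor $[k]^2-[k_j]^2$ does not depend on $k_j$, so $\G_N$ is symmetric for the counting measure. This factor vanishes on the $j$th axis. Hence $\G_N\phi(0)=0$, and the value $\phi(0)$ plays no role elsewhere. We shall use the following comparison property:
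\begin{equation}\label{compare}
\phi\le\psi\text{ on }\Z_N^d\setminus\{0\}\ \text{ and }\ \phi(k)=\psi(k)\quad\Longrightarrow\quad\G_N\phi(k)\le\G_N\psi(k).
\end{equation}

\begin{lem}\label{lem-gen}
For every configuration and every $k\in\Z_N^d$,
\begin{align}
A_N\big(|\hat\xi(k)|^2\big)&=\big(\G_N|\hat\xi|^2\big)(k),\qquad A_N\hat\xi(k)=-4\pi^2\kappa_N[k]^2\,\hat\xi(k),\label{A-action}\\
\big|NL_N\hat\xi(k)+2\pi\ii\,\hat J(k)k\big|&\lesssim\frac{|k|^2}N\sum_{y\in B}|\hat R_y(k)|,\label{L-linear}\\
NL_N\big(|\hat\xi(k)|^2\big)&\le4\pi[k]\,|\hat\xi(k)|\,|\hat J(k)|+\frac{[k]^2}N\,e(k),\label{L-square}
\end{align}
where $e(k)\ge0$ depends on the configuration and $\sum_ke(k)\lesssim1$.
\end{lem}

\begin{proof}
Put $\vartheta_i=2\pi k_i/N$. A slip adds to $\hat\xi(k)$ the quantity
\begin{equation}\label{jump}
(e^{-\ii\varsigma\vartheta_i}-1)P,\qquad P=\frac1{N^d}\sum_{x:\,x_j\in I}\xi(\eta(x))e^{-2\pi\ii k\cdot x/N}=\sum_{q\in\Z_N}\widehat\one_I(q)\,\hat\xi(k-qe_j).
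\end{equation}
Averaged over the two signs, the increments of $\hat\xi(k)$ and of $|\hat\xi(k)|^2$ are, respectively,
\begin{equation*}
-(1-\cos\vartheta_i)P\qquad\text{and}\qquad2(1-\cos\vartheta_i)\Big(|P|^2-{\rm Re}\big(\overline{\hat\xi(k)}\cdot P\big)\Big).
\end{equation*}
Multiply by $g(w/N)$ and sum over $a,w,i,j$. By \eqref{orth} and $N^2(1-\cos\vartheta_i)=2\pi^2[k_i]^2$, we obtain \eqref{A-action}.

By (H1) we have $\sum_yR_y=0$. Therefore
\begin{equation*}
NL_N\hat\xi(k)=\sum_{y\in B}N\big(e^{-2\pi\ii k\cdot y/N}-1\big)\hat R_y(k),
\end{equation*}
and Taylor's formula gives \eqref{L-linear}. Again by (H1), one transition changes $\hat\xi(k)$ by $O(|k|N^{-d-1})$, so
\begin{equation}\label{carre}
NL_N\big(|\hat\xi(k)|^2\big)-2\,{\rm Re}\big(\overline{\hat\xi(k)}\cdot NL_N\hat\xi(k)\big)\lesssim|k|^2N^{-d-1}.
\end{equation}
Since $|k|-[k]\lesssim[k]^2/N$, this proves \eqref{L-square} with $e(k)=C\big(|\hat\xi(k)|^2+\sum_y|\hat R_y(k)|^2+N^{-d}\big)$.
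\end{proof}

\subsection{Uniform coercivity estimate}

For $b\ge0$ let $\phi_b(k)=[k]^{-1-b}$ if $k\ne0$, and $\phi_b(0)=1$.

\begin{prop}\label{key}
The following estimates hold uniformly in $N\le\infty$.
\begin{itemize}
\item[\rm(i)] Let $0\le b\le1/2$ and $\phi(k)=\Phi([k])$ for $k\ne0$. Assume that $\Phi\in C^2(0,\infty)$ and $|\Phi^{(n)}(R)|\le C_0R^{-1-b-n}$ for $n=0,1,2$. Then $|\G_N\phi(k)|\lesssim C_0[k]^{-b}$ for all $k\ne0$.
\item[\rm(ii)] For every $\beta<4\Lambda/3$ there is $\delta\in(0,1/2]$ such that
\begin{equation*}
\G_N\phi_b(k)\le-\beta[k]^{-b}\qquad\text{whenever }0\le b\le\delta\text{ and }\delta^{-1}\le[k]\le\delta N .
\end{equation*}
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1: Proof of (i).} We may take $C_0=1$. Fix $j$, and let $\Gamma_j$ be the $j$th term of \eqref{G}. Put $R=[k]$ and $\rho^2=R^2-[k_j]^2$. We may assume $\rho>0$, since otherwise $\Gamma_j=0$. The function $\varrho(t)=(\rho^2+[k_j+t]^2)^{1/2}$ satisfies $|\varrho'|\le1$ and $|\varrho''|\le2/\varrho$. Hence $|(\Phi\circ\varrho)''|\lesssim R^{-3-b}$ for $|t|\le R/2$.

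As $\gamma_N$ is even, first differences can be replaced by symmetric second differences. For $\varepsilon\le1/2$, this shows that
\begin{equation}\label{near}
\text{the terms with }|q|\le\varepsilon R\text{ contribute }O(\varepsilon\rho^2R^{-2-b})\text{ to }\Gamma_j .
\end{equation}
Among the terms with $|q|>R/2$, those with $[k_j+q]\ge R$ contribute $O(\rho^2R^{-2-b})$, because $\sum_{|q|>R/2}q^{-2}\lesssim R^{-1}$. There are $O(R)$ other terms, each of size $O(\rho^2R^{-2}\rho^{-1-b})$. Altogether,
\begin{equation}\label{Gamma-j}
|\Gamma_j|\lesssim R^{-b}(\rho/R)^{1-b}\le R^{-b}(\rho/R)^{1/2}.
\end{equation}

\textbf{Step 2: An explicit integral.} For $|s|<1$ let $Q(t)=(1+2st+t^2)^{1/2}$. Differentiation shows that
\begin{equation*}
\frac{Q^{-1}-1}{t^2}=\Big(\frac{1-Q}t\Big)'-\frac s{tQ}.
\end{equation*}
The function $(1-Q)/t$ is smooth at $0$ and tends to $\mp1$ at $\pm\infty$. The substitution $t\mapsto1/t$ gives
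\begin{equation*}
{\rm p.v.}\!\int_\R\frac{\dd t}{tQ(t)}=\int_0^\infty\Big(\frac1{Q(t)}-\frac1{Q(-t)}\Big)\dd t=\Big[\log\frac{t+s+Q(t)}{t-s+Q(-t)}\Big]_0^\infty=-2\artanh s .
\end{equation*}
Consequently
\begin{equation}\label{integral}
(1-s^2)\ {\rm p.v.}\!\int_\R\frac{Q^{-1}-1}{t^2}\,\dd t=-2H(s),\qquad H(s):=(1-s^2)(1-s\artanh s).
\end{equation}
Set $H(\pm1)=0$. Expanding in a power series, we find for $|s|\le1$ that
\begin{equation*}
H(s)=1-2s^2+\sum_{n\ge2}\frac{2s^{2n}}{(2n-3)(2n-1)}\ge1-2s^2+\frac23s^4 .
\end{equation*}
For every unit vector $\omega\in\R^d$ it follows that
\begin{equation}\label{H-sum}
\sum_{j=1}^dH(\omega_j)\ge d-2+\frac2{3d}\ge\frac13 .
\end{equation}

\textbf{Step 3: Proof of (ii).} If (ii) fails, there is a sequence of triples $(b,N,k)$ with $b\to0$, $R=[k]\to\infty$ and $R/N\to0$, along which $R^b\G_N\phi_b(k)>-\beta$. Since $|k|/R\to1$, we may assume that $k/R$ tends to a unit vector $\omega$. We claim that, for $\phi=\phi_b$ and every $j$,
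\begin{equation}\label{claim}
R^b\,\Gamma_j\to-4\Lambda H(\omega_j).
\end{equation}
In view of \eqref{H-sum}, this is a contradiction.

If $|\omega_j|=1$, then $\rho/R\to0$ and \eqref{claim} follows from \eqref{Gamma-j}. Otherwise $\rho^2/R^2\to1-\omega_j^2>0$. By \eqref{near}, the terms with $|q|\le\varepsilon R$ contribute $O(\varepsilon)$ to $R^b\Gamma_j$. So do those with $|q|>R/\varepsilon$, because $\phi_b(k+qe_j)\le\rho^{-1-b}$. In the remaining range, \eqref{gamma-asym} and $R/N\to0$ give, uniformly in $q$,
\begin{equation*}
4\pi^2q^2\gamma_N(q)\to2\Lambda,\qquad R^{1+b}\phi_b(k+qe_j)-\big|\omega+(q/R)e_j\big|^{-1}\to0 .
\end{equation*}
This part of $R^b\Gamma_j$ is therefore, up to $o(1)$, a Riemann sum of mesh $1/R$ for
\begin{equation*}
2\Lambda(1-\omega_j^2)\int_{\varepsilon<|t|<1/\varepsilon}\frac{|\omega+te_j|^{-1}-1}{t^2}\,\dd t .
\end{equation*}
Letting $\varepsilon\to0$ and using \eqref{integral} with $s=\omega_j$, we obtain \eqref{claim}.
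\end{proof}

From now on we assume \eqref{threshold}. We fix $\beta$ with
\begin{equation}\label{beta}
4\pi\Lip(F)<\beta<4\Lambda/3,
\end{equation}
and we fix the corresponding $\delta$.

\section{One-block and two-block estimates}\label{sec-blocks}

Let $\mathsf m_N$ be the law of $\tau_x\eta_t$ averaged over $x\in\Z_N^d$ and $t\in[0,T]$. By periodic extension it is a measure on $S^{\Z^d}$. For $f\in\{\xi,J\}$ put
\begin{equation*}
a_N^f(k)=\E\int_0^T|\hat f(k)(\eta_t)|^2\,\dd t,\qquad\mu_N^f=\sum_{k\in\Z_N^d}a_N^f(k)\,\delta_{k/N}.
\end{equation*}
The $\mu_N^f$ are measures on $\T^d$ with bounded mass. Call a sequence $N\to\infty$ \emph{good} if, along it,
\begin{equation*}
\mathsf m_N\to\mathsf m\ \text{ and }\ \mu_N^f\to\mu^f\ \text{ weakly},\qquad a_N^f(k)\to a^f(k)\ \text{ for all }k\in\Z^d,
\end{equation*}
for $f=\xi$ and $f=J$. By compactness, every sequence has a good subsequence. In this section all limits in $N$ are taken along a fixed good sequence. The mesoscopic mass of $f$ is
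\begin{equation*}
V^f=\mu^f(\{0\})-\sum_{k\in\Z^d}a^f(k)\ \ge0 .
\end{equation*}

The first estimate is proved by the entropy argument of \cite{GPV}. The slips play no part in it.

\begin{lem}\label{one-block}
For every local function $f$, $\ \lim_{\ell\to\infty}\lim_{N\to\infty}\|f^\ell-\tilde f(\xi^\ell)\|_N=0$.
\end{lem}

\begin{proof}
Let $h_t$ be the density of the law of $\eta_t$ with respect to $\nu_N$. Its entropy $\int h_t\log h_t\,\dd\nu_N$ lies in $[0,CN^d]$, because $\nu>0$. Slips permute the sites, so $\nu_N$ is invariant for $NL_N+A_N$. Invariance and the inequality $u\log(v/u)\le v-u-(\sqrt v-\sqrt u)^2$ give, after dropping the terms due to slips,
\begin{equation*}
\frac{\dd}{\dd t}\int h_t\log h_t\,\dd\nu_N\le-N\sum_x\mathcal E_x(h_t),
\end{equation*}
where
\begin{equation*}
\mathcal E_x(h)=\int\sum_\sigma c(\tau_x\eta|_B,\sigma)\Big(\sqrt{h(\eta^{x,\sigma})}-\sqrt{h(\eta)}\Big)^2\dd\nu_N .
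\end{equation*}
The map $(u,v)\mapsto(\sqrt v-\sqrt u)^2$ is convex. Hence the density $\bar h$ of $\mathsf m_N$ satisfies $\mathcal E_0(\bar h)\lesssim1/N$, and so does the density of its marginal on any finite set $A\supset B$.

Let $N\to\infty$, and note that $\mathsf m$ is translation invariant. For every finite $A\subset\Z^d$, we find that the density of the $A$-marginal of $\mathsf m$ with respect to $\nu^{\otimes A}$ is unchanged by transitions inside $A$. By (H3)(a), $\mathsf m$ is then invariant under exchanges of neighbors, hence under all finite permutations. De Finetti's theorem gives $\mathsf m=\int p^{\otimes\Z^d}\,\Theta(\dd p)$ for some probability $\Theta$.

For a transition $(\sigma,\sigma')$ and $\zeta\in S^{A\setminus B}$, the invariance of the density reads
\begin{equation*}
\int\Big(\prod_{y\in B}\frac p\nu(\sigma(y))-\prod_{y\in B}\frac p\nu(\sigma'(y))\Big)\prod_{y\in A\setminus B}p(\zeta(y))\ \Theta(\dd p)=0 .
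\end{equation*}
The last product is an arbitrary monomial in $p$, so the bracket vanishes $\Theta$-almost everywhere. Thus $\Theta$ is carried by $\{p_u:u\in\D\}$. Finally,
\begin{equation*}
\lim_{N\to\infty}\|f^\ell-\tilde f(\xi^\ell)\|_N^2=T\int\big|f^\ell(0)-\tilde f(\xi^\ell(0))\big|^2\,\dd\mathsf m .
\end{equation*}
The right-hand side tends to $0$ as $\ell\to\infty$, by the law of large numbers under each $p_u^{\otimes\Z^d}$ and the continuity of $\tilde f$.
\end{proof}

We come to the main step.

\begin{prop}\label{two-block}
We have $\ \lim_{\varepsilon\to0}\lim_{\ell\to\infty}\lim_{N\to\infty}\big\|\xi^\ell-\xi^{\lfloor\varepsilon N\rfloor}\big\|_N=0$.
\end{prop}

\begin{proof}
Write $n=\lfloor\varepsilon N\rfloor$, and let ${\rm LIM}$ denote the iterated limit in the statement.

\smallskip
\textbf{Step 1: Two formulas for $V^f$.} The Fourier modes of $f^\ell$ are $D_\ell(k/N)\hat f(k)$, where
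\begin{equation*}
D_\ell(\theta)=\prod_{i=1}^d\frac{\sin((2\ell+1)\pi\theta_i)}{(2\ell+1)\sin(\pi\theta_i)} .
\end{equation*}
This function is continuous on $\T^d$, bounded by $1$, and tends pointwise to $\one_{\{0\}}$ as $\ell\to\infty$. Hence
\begin{equation*}
{\rm LIM}\int D_\ell^2\,\dd\mu_N^f=\mu^f(\{0\}).
\end{equation*}
On the other hand $|D_n(k/N)|\lesssim(\varepsilon|k|)^{-1}$ uniformly in $N$. For fixed $k$ we have $D_\ell(k/N)\to1$ and $D_n(k/N)\to\prod_i\sin(2\pi\varepsilon k_i)/(2\pi\varepsilon k_i)$. In sums containing a factor $D_n$, we may therefore let $N\to\infty$ term by term. This gives
\begin{equation*}
{\rm LIM}\int D_\ell^{\,p}D_n^{\,p'}\,\dd\mu_N^f=\sum_ka^f(k)\qquad\text{for integers }p\ge0,\ p'\ge1 .
\end{equation*}
Apply these two formulas to $(D_\ell-D_n)^2$ and to $D_\ell^2(1-D_n)$. By Parseval's identity,
\begin{equation}\label{V-formulas}
V^f={\rm LIM}\,\|f^\ell-f^n\|_N^2={\rm LIM}\ \frac1{2(2n+1)^d}\sum_{|z|_\infty\le n}\|f^\ell(\cdot+z)-f^\ell\|_N^2 .
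\end{equation}
By the first formula, it suffices to prove that $V^\xi=0$. In the second formula for $f=J$, Lemma \ref{one-block} allows us to replace $J^\ell$ by $F(\xi^\ell)$. Therefore
\begin{equation}\label{VJ}
V^J\le\Lip(F)^2\,V^\xi .
\end{equation}

\textbf{Step 2: A weight for the mesoscopic range.} Take $b=\delta$, $K\ge1/\delta$, $0<\alpha\le\delta$ and $N\ge K/\alpha$. Define $\phi(0)=1/K$ and
\begin{equation*}
\phi(k)=\min\big\{K^{-1},\ \phi_0(k),\ (\alpha N)^b\phi_b(k)\big\},\qquad k\ne0 .
\end{equation*}
Then $[k]\phi(k)=[k]/K$ for $[k]\le K$. For $[k]>K$,
\begin{equation*}
[k]\phi(k)=\min\big\{1,(\alpha N/[k])^b\big\}=\Psi_\alpha(k/N),\qquad
\Psi_\alpha(\theta):=\min\Big\{1,\,(\pi\alpha)^b\Big(\sum_i\sin^2\pi\theta_i\Big)^{-b/2}\Big\}.
\end{equation*}
The function $\Psi_\alpha$ is continuous on $\T^d$ and decreases to $\one_{\{0\}}$ as $\alpha\to0$. Since $[k]\lesssim N$, we also have
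\begin{equation}\label{small}
[k]^2\phi(k)/N\le\alpha^b([k]/N)^{1-b}\lesssim\alpha^b .
\end{equation}

At each $k$ we apply \eqref{compare} with the function that attains the minimum, and then Proposition \ref{key}. For $[k]\le K$ this gives $\G_N\phi(k)\le0$. For $K<[k]\le\delta N$ it gives $\G_N\phi(k)\le-\beta\Psi_\alpha(k/N)$. For $[k]>\delta N$, both $\G_N\phi(k)$ and $\Psi_\alpha(k/N)$ are at most $C\alpha^b$. Thus, for all $k$,
\begin{equation}\label{G-phi}
\G_N\phi(k)\le-\beta\,\Psi_\alpha(k/N)\one_{[k]>K}+C\alpha^b ,
\end{equation}
with $C$ independent of $N$, $K$ and $\alpha$.

\smallskip
\textbf{Step 3: Conclusion.} The function $\sum_k\phi(k)|\hat\xi(k)|^2$ takes values in $[0,C/K]$. We apply Dynkin's formula to it on $[0,T]$. Lemma \ref{lem-gen}, the symmetry of $\G_N$ and \eqref{small} yield
\begin{equation*}
-\sum_ka_N^\xi(k)\,\G_N\phi(k)\le4\pi\sum_k[k]\phi(k)\sqrt{a_N^\xi(k)\,a_N^J(k)}+\frac CK+C\alpha^b .
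\end{equation*}
Put $X^f=\sum_{[k]>K}\Psi_\alpha(k/N)\,a_N^f(k)$. By \eqref{G-phi} and the Cauchy--Schwarz inequality,
\begin{equation}\label{X}
\beta X^\xi\le4\pi\sqrt{X^\xi X^J}+4\pi\sum_{[k]\le K}\frac{[k]}K\sqrt{a_N^\xi(k)\,a_N^J(k)}+\frac CK+C\alpha^b .
\end{equation}

Let $N\to\infty$, then $\alpha\to0$, then $K\to\infty$. For large $N$ the set $\{[k]\le K\}$ equals $\{|k|\le K\}$, so the successive limits of $X^f$ are
\begin{equation*}
\int\Psi_\alpha\,\dd\mu^f-\sum_{|k|\le K}a^f(k),\qquad\mu^f(\{0\})-\sum_{|k|\le K}a^f(k),\qquad V^f .
\end{equation*}
The remaining sum in \eqref{X} tends to $0$ by dominated convergence, since $\sqrt{a^\xi a^J}$ is summable. With \eqref{VJ}, we arrive at
\begin{equation*}
\beta V^\xi\le4\pi\sqrt{V^\xi V^J}\le4\pi\Lip(F)\,V^\xi .
\end{equation*}
By \eqref{beta}, $V^\xi=0$.
\end{proof}

Let $\chi_\varepsilon$ be the uniform probability density on $[-\varepsilon,\varepsilon]^d$.

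\begin{cor}\label{replace}
For every local function $f$ and every $\varphi\in C([0,T]\times\T^d)$,
\begin{equation*}
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\E\int_0^T\bigg|\frac1{N^d}\sum_x\varphi\Big(t,\frac xN\Big)f(\tau_x\eta_t)-\int_{\T^d}\varphi\,\tilde f(U^N_t*\chi_\varepsilon)\,\dd x\bigg|\,\dd t=0 .
\end{equation*}
\end{cor}

\begin{proof}
Since $\varphi$ is uniformly continuous, $f(\tau_x\eta_t)$ can be replaced by $f^\ell(x)$. By Lemma \ref{one-block} we can replace this by $\tilde f(\xi^\ell(x))$. Since $\tilde f$ is Lipschitz, Proposition \ref{two-block} lets us pass to $\tilde f(\xi^{\lfloor\varepsilon N\rfloor}(x))$. Finally, $\xi^{\lfloor\varepsilon N\rfloor}(\lfloor N\,\cdot\rfloor)$ and $U^N*\chi_\varepsilon$ differ uniformly by $O(1/(\varepsilon N))$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

We use two classical results. The first is \cite[Theorem 2.2]{KP}. Suppose that adapted c\`adl\`ag pairs $(Y^N,M^N)$ converge in law to $(Y,M)$ in the Skorokhod topology, and that the $M^N$ are martingales with $\sup_N\E[M^N]_T<\infty$. Then $\int Y^N_-\,\dd M^N$ converges jointly with them to $\int Y_-\,\dd M$. The second is the Yamada--Watanabe theorem in the general form of \cite{Kur}: existence on some filtered probability space and pathwise uniqueness together imply strong existence and uniqueness of the joint law of the solution and the noise.

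\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Part 1: Tightness.} Suppose that $U_0^N\to U_0$ in probability. The process $W^N$ is a centered L\'evy process whose coordinates have jumps of size at most $1/N$. By \eqref{orth}, the martingales $W^{N,ij}_q$, $q\in\Z_N$, are orthogonal, with predictable brackets $\gamma_N(q)t$. By the functional central limit theorem, $W^N$ converges in law to $W$.

Fix $k\in\Z^d$, and let $Z_k(t)$ be the value of $\hat\xi(k)$ at $\eta_t$. In this part and the next, constants may depend on $k$. Note that $Z_k-\widehat{U^N}(k)=O(1/N)$. We split the jumps of $Z_k$ into three groups.
\begin{itemize}
\item The jumps due to transitions have compensator $\int(-2\pi\ii\hat J(k)k+O(1/N))\,\dd t$, by \eqref{L-linear}. The corresponding martingale has bracket $O(N^{-d-1})\,\dd t$, by \eqref{carre}.
\item The parts $(\cos\vartheta_i-1)P$ of the jumps \eqref{jump} have compensator $-4\pi^2\kappa_N[k]^2\int Z_k\,\dd t$, by \eqref{A-action}. They have size $O(N^{-2})$ and total rate $O(N^2)$, so the corresponding martingale has bracket $O(N^{-2})\,\dd t$.
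\item The parts $-\ii\varsigma\sin\vartheta_i\,P$ add up exactly to
\begin{equation*}
-\ii\sum_{i\ne j}N\sin\vartheta_i\sum_{q\in\Z_N}\int_0^tZ_{k-qe_j}(s-)\,\dd W^{N,ij}_q(s).
\end{equation*}
Here $N\sin\vartheta_i=2\pi k_i+O(N^{-2})$, and the terms with $|q|>M$ have bracket $O(1/M)\,\dd t$.
\end{itemize}
Thus $Z_k$ has bounded drift, a bracket with bounded density, and jumps of size $O(1/N)$. By Aldous' criterion it is tight, with continuous limit points. The topology of the compact set $\K$ is that of convergence of all Fourier coefficients. Hence $(U^N,W^N)$ is tight, with continuous limit points.

\medskip
\textbf{Part 2: Limit points are solutions.} Take a good sequence along which $(U^N,W^N)$ converges in law to some $(U,W)$. The increments of $W^N$ after time $t$ are independent of the history of $(U^N,W^N)$ up to $t$, and this property passes to the limit.

For fixed $\varepsilon$, the map $v\mapsto\tilde f(v*\chi_\varepsilon)$ is continuous from $\K$ to $L^2$. Moreover $\tilde f(v*\chi_\varepsilon)\to\tilde f(v)$ boundedly in $L^2$ as $\varepsilon\to0$. Corollary \ref{replace} therefore gives \eqref{local-eq} along our sequence, jointly with the convergence of $(U^N,W^N)$.

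By Part 1 and Doob's inequality, for $N>2M$,
\begin{equation*}
\begin{split}
Z_k(t)=Z_k(0)&-2\pi\ii\int_0^t\hat J(k)k\,\dd s-4\pi^2\kappa|k|^2\int_0^tZ_k\,\dd s\\
&-2\pi\ii\sum_{i\ne j}k_i\sum_{|q|\le M}\int_0^tZ_{k-qe_j}(s-)\,\dd W^{N,ij}_q(s)+{\rm Err}(t),
\end{split}
\end{equation*}
where $\E\sup_t|{\rm Err}(t)|^2\lesssim N^{-2}+M^{-1}$. We pass to the limit in the current by \eqref{local-eq} with $f=J$, and in the stochastic integrals by \cite{KP}. By Fatou's lemma, $U$ satisfies \eqref{weak} with the series cut at $|q|\le M$, up to an error of mean square $O(1/M)$. Letting $M\to\infty$ shows that $U$ is a solution starting from $U_0$.

Every $U_0\in\K$ can occur as an initial profile. Indeed, let $u^N(x)$ be the average of $U_0$ on the cell $N^{-1}(x+[0,1)^d)$, and take
\begin{equation}\label{initial}
\eta_0\sim\bigotimes_xp_{u^N(x)} .
\end{equation}
Then $U_0^N\to U_0$ in probability by the law of large numbers. So solutions exist for all data.

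\medskip
\textbf{Part 3: Pathwise uniqueness.} Let $U^1,U^2$ be solutions with the same filtration and the same noise. Put $Y=U^1-U^2$, $G=F(U^1)-F(U^2)$ and $a_t(k)=\E|\widehat Y_t(k)|^2$. We apply It\^o's formula to a single mode in \eqref{weak}. The quadratic variation contributes $4\pi^2\sum_{i\ne j}k_i^2\sum_q\gamma(q)a_t(k-qe_j)$. By \eqref{Lambda}, the Laplacian contributes $-4\pi^2\sum_{i\ne j}k_i^2\sum_q\gamma(q)a_t(k)$. Therefore
\begin{equation}\label{mode}
a_t(k)\le a_0(k)+\int_0^t\Big(\G_\infty a_s(k)+4\pi|k|\,\E\big[|\widehat Y_s(k)|\,|\widehat G_s(k)|\big]\Big)\dd s .
\end{equation}

Let $\zeta:\R\to[0,1]$ be smooth, compactly supported and equal to $1$ near $0$. Put $\psi_M(k)=\phi_0(k)\zeta(|k|/M)$. We multiply \eqref{mode} by this finitely supported weight and sum over $k$. Since $\G_\infty$ is symmetric, $|k|\psi_M(k)\le1$ and $\|G\|_{L^2}\le\Lip(F)\|Y\|_{L^2}$, we get
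\begin{equation*}
\sum_k\psi_Ma_t\le\sum_k\psi_Ma_0+\int_0^t\Big(\sum_ka_s\,\G_\infty\psi_M+4\pi\Lip(F)\,\E\|Y_s\|_{L^2}^2\Big)\dd s .
\end{equation*}
By Proposition \ref{key}(i) with $b=0$, the functions $\G_\infty\psi_M$ are uniformly bounded. They converge pointwise to $\G_\infty\phi_0$, because $\gamma$ is summable. As $\sum_ka_s(k)$ is bounded, we may let $M\to\infty$.

Proposition \ref{key} also gives $\G_\infty\phi_0\le-\beta+C\phi_0$ on all of $\Z^d$, since $\phi_0\ge\delta$ for $|k|\le1/\delta$. Hence $y(t)=\sum_k\phi_0(k)a_t(k)$, which is comparable to $\E\|Y_t\|_{H^{-1/2}}^2$, satisfies
\begin{equation*}
y(t)+\big(\beta-4\pi\Lip(F)\big)\int_0^t\E\|Y_s\|_{L^2}^2\,\dd s\le y(0)+C\int_0^ty(s)\,\dd s .
\end{equation*}
By \eqref{beta} and Gr\"onwall's lemma,
\begin{equation*}
\sup_{t\le T}\E\|Y_t\|_{H^{-1/2}}^2+\int_0^T\E\|Y_t\|_{L^2}^2\,\dd t\lesssim\E\|Y_0\|_{H^{-1/2}}^2 .
\end{equation*}
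Since the paths are continuous in $\K$, pathwise uniqueness follows.

\medskip
\textbf{Part 4: Conclusion.} By the Yamada--Watanabe theorem, the solution is strong and the law of $(U,W)$ is unique. Every sequence of values of $N$ has a good subsequence along which $(U^N,W^N)$ converges in law. Parts 1 and 2 therefore prove (i) and (ii) for the full sequence.

For (iii), we apply Parts 1 and 2 to the triple $(U^N,\bar U^N,W^N)$, along sequences that are good for both copies. Each limit point consists of two solutions with a common filtration, noise and initial datum. They coincide by Part 3. Since the limits are continuous, $\sup_t\|U^N_t-\bar U^N_t\|_{H^{-1/2}}$ tends to $0$ in law, hence in probability.
\end{proof}

\appendix

\section{Equilibrium states and examples}

\begin{proof}[Proof of Lemma \ref{lem-Lip}]
For $\lambda\in\R^m$, the probability $p$ proportional to $\nu e^{\lambda\cdot\xi}$ is balanced by (H1). As for any minimal exponential family on a finite set, the map from $\lambda$ to the mean $u$ of $\xi$ is a diffeomorphism of $\R^m$ onto the interior of $\D$.

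Let $X$ be the $(m+1)\times|S|$ matrix with columns $(1,\xi(s))$, and let $P={\rm diag}(p)$. The vector $\log(p/\nu)$ lies in the range of $X^\top$, and $Xp=(1,u)$. Differentiating these two relations gives
\begin{equation*}
\dd p=PX^\top(XPX^\top)^{-1}(0,\dd u).
\end{equation*}
This matrix is bounded uniformly in $P$, a known fact on weighted least squares \cite{Ste,BT}. To see it, start from the Cauchy--Binet formula
\begin{equation*}
\det(XPX^\top)=\sum_{A\subset S,\ |A|=m+1}(\det X_A)^2\prod_{s\in A}p(s),
\end{equation*}
and take the logarithmic gradient in $X$. The terms with $\det X_A=0$ have zero gradient. So $2(XPX^\top)^{-1}XP$ is a convex combination of the finitely many matrices $\nabla_X\log(\det X_A)^2$ with $\det X_A\ne0$, and these do not depend on $P$.

Thus $u\mapsto p$ is Lipschitz on the convex interior of $\D$, and it extends to $\D$. Limits of balanced probabilities are balanced. Uniqueness is (H3)(b).
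\end{proof}

\subsection*{Example 1: Multi-species exclusion}

Let $S=\{0,\dots,m\}$, and let $\xi$ consist of the indicators of the species $1,\dots,m$. Give each species a drift $v(s)\in\R^d$. The states $(s,s')$ at $(x,x+e_i)$ are exchanged at rate $c_0+\frac12(v(s)-v(s'))\cdot e_i$, where $c_0$ is such that all rates are positive.

Conditions (H1) and (H3) are immediate. The total rate into a configuration minus the total rate out of it is $\sum_{x,i}(v(\eta(x+e_i))-v(\eta(x)))\cdot e_i=0$. So (H2) holds with $\nu$ uniform. With $u_0=1-u_1-\dots-u_m$, the flux of species $s$ is
\begin{equation*}
F_s(u)=u_s\Big(v(s)-\sum_{s'=0}^mu_{s'}v(s')\Big).
\end{equation*}

\subsection*{Example 2: A gas with mass and momentum}

This model is from \cite{EMY}. Let $\mathcal V=\{\pm e_1,\dots,\pm e_d\}$, $S=\{0,1\}^{\mathcal V}$ and $\xi(s)=\sum_{v\in\mathcal V}s_v\,(1,v)$. A particle of velocity $v$ jumps by $e\in\mathcal V$ at rate $c_0+\frac12e\cdot v$, with $c_0>1/2$, unless the target site holds a particle of that velocity. At rate $1$, two particles at one site with velocities $\pm e_i$ take the velocities $\pm e_j$, if both are free. Then (H1) holds, and so does (H2) with $\nu$ uniform. Condition (H3)(a) holds because the velocities can be exchanged one at a time.

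Let $p$ be balanced. Write a state as $(s_v,\zeta)$, where $\zeta$ collects the other occupation numbers. The jumps give $p(1,\zeta)p(0,\zeta')=p(0,\zeta)p(1,\zeta')$. Hence the $s_v$ are independent under $p$, with some means $n_v$. Put $\mathsf a_i=n_{e_i}n_{-e_i}$ and $\mathsf b_i=(1-n_{e_i})(1-n_{-e_i})$. The collisions give $\mathsf a_i\mathsf b_j=\mathsf a_j\mathsf b_i$.

A second balanced probability with the same mass and momentum has means $n'_{\pm e_i}=n_{\pm e_i}+t_i$ with $\sum_it_i=0$. If $t_i>0>t_j$, then
\begin{equation*}
\mathsf a_i'\mathsf b_j'>\mathsf a_i\mathsf b_j=\mathsf a_j\mathsf b_i>\mathsf a_j'\mathsf b_i',
\end{equation*}
which is impossible. This proves (H3)(b). The flux is $F=\sum_vn_v(1-n_v)\,(1,v)\otimes v$.

\section{Proof of Proposition \ref{prop-entropy}}

\begin{proof}
\textbf{Step 1: The entropy inequality.} Let $\Pi(\lambda)=\log\sum_s\nu(s)e^{\lambda\cdot\xi(s)}$. On $\D$, the function $\Ent$ is the Legendre transform of $\Pi$. In the interior, $\nabla\Ent(u)$ is the parameter $\lambda$ of $p_u$.

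By Theorem \ref{main}, we may compute the law of $U$ from the initial state \eqref{initial}. By Jensen's inequality, its entropy relative to $\nu_N$ is at most $N^d\int\Ent(U_0)\,\dd x$, and this entropy does not increase in time. For $\lambda_1,\dots,\lambda_n\in C(\T^d;\R^m)$ put
\begin{equation*}
\Phi(\eta)=\max_{l\le n}\sum_x\big(\lambda_l(x/N)\cdot\xi(\eta(x))-\Pi(\lambda_l(x/N))\big).
\end{equation*}
Then $\int e^\Phi\,\dd\nu_N\le n$. The variational formula for the entropy gives $\E\Phi(\eta_t)\le N^d\int\Ent(U_0)\,\dd x+\log n$. Dividing by $N^d$ and letting $N\to\infty$, we get
\begin{equation*}
\E\max_{l\le n}\int\big(\lambda_l\cdot U_t-\Pi(\lambda_l)\big)\,\dd x\le\int\Ent(U_0)\,\dd x .
\end{equation*}
If $(\lambda_l)$ is dense in $C(\T^d;\R^m)$, the maximum increases to $\int\Ent(U_t)\,\dd x$ as $n\to\infty$. This proves the first assertion.

\smallskip
\textbf{Step 2: A symmetry of the flux.} The following is a form of the Onsager relations, cf.\ \cite{TV}. Let $u\in C^2(\T^d)$ take values in the interior of $\D$, and let $\lambda=\nabla\Ent(u)$. Let $h$ be the density of $\bigotimes_xp_{u(x/N)}$ with respect to $\nu_N$. Since $\log z\le z-1$, assumption (H2) gives
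\begin{equation*}
\int h\,L_N\log h\,\dd\nu_N\le\int L_Nh\,\dd\nu_N=0 .
\end{equation*}
Multiplied by $N^{1-d}$, the left-hand side tends to $\int\nabla\lambda:F(u)\,\dd x$. Replacing $u(x)$ by $u(-x)$ changes the sign of this integral. Hence
\begin{equation}\label{Onsager}
\int_{\T^d}\nabla\lambda:F(u)\,\dd x=0 .
\end{equation}
Taking the first variation in $u$, we find that at every point and for all $z\in\R^m$,
\begin{equation}\label{variation}
\nabla\lambda:\big(DF(u)z\big)=z\cdot D^2\Ent(u)\Div F(u).
\end{equation}

\textbf{Step 3: Relative entropy.} We follow the weak--strong argument of Dafermos \cite{Daf}. Let $u$ be the classical solution and $\lambda=\nabla\Ent(u)$. By \eqref{Onsager}, $\int\Ent(u_t)\,\dd x$ is constant. The right-hand side of \eqref{variation} equals $-z\cdot\partial_t\lambda$. The quantity $\Ent(U)-\Ent(u)-\lambda\cdot(U-u)$ is the entropy of $p_U$ relative to $p_u$, so by Pinsker's inequality it is at least $c|U-u|^2$ for some $c>0$. Step 1 now gives
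\begin{equation*}
c\,\E\|U_t-u_t\|_{L^2}^2\le-\E\int\lambda_t\cdot(U_t-u_t)\,\dd x .
\end{equation*}
By \eqref{weak}, $\partial_t\E U+\Div\E F(U)=\kappa\Delta\E U$. Testing this equation and \eqref{Euler} with $\lambda$, and using \eqref{variation}, we see that the right-hand side equals
\begin{equation*}
-\E\int_0^t\!\!\int\Big(\nabla\lambda:\big(F(U)-F(u)-DF(u)(U-u)\big)+\kappa\,\Delta\lambda\cdot U\Big)\dd x\,\dd s .
\end{equation*}
The flux $F$ is bounded on $\D$ and smooth near the compact range of $u$. So this expression is at most $C\int_0^t\E\|U_s-u_s\|_{L^2}^2\,\dd s+C\kappa$, with $C$ independent of $g$. Gr\"onwall's lemma finishes the proof.
\end{proof}

\end{document}
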